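\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\go}{{\mathfrak o}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gu}{{\mathfrak u}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\spl}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ti}{\widetilde}

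\begin{document}

\title[Quadratic twists of $L$-functions of degree six]
{On a theorem of Linnik type for quadratic twists of
symplectic $L$-functions of degree six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quadratic twists of a symplectic automorphic $L$-function
of degree at most six over a number field, assuming that its central
value is not zero. Outside a fixed finite set of places, every finite
collection of local conditions is satisfied by a twist with non-zero
central value whose conductor is bounded by a fixed power of the modulus
of the conditions. A power lower bound for the number of non-vanishing
twists follows.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The purpose of this paper is to construct quadratic twists of
$L$-functions of degree six which do not vanish at the center,
with control of both their local behavior and their size.

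Let $k$ be a number field and $\cA_2$ the set of isomorphism classes of
separable quadratic $k$-algebras. Wright and Yukie \cite{wryu}
parameterized $\cA_2$ by rational orbits of prehomogeneous vector spaces.
Taniguchi \cite{tani} extended this to the inner forms of $D_5$ type, and
noted that the global zeta function then splits into Euler products
indexed by quadratic algebras. Such a decomposition is valuable because a
functional equation for the sum relates the arithmetic invariants of
different algebras. If a cusp form is inserted in the zeta function, these
invariants become periods, and hence central $L$-values. Suzuki and
Wakatsuki \cite{suwa} obtained non-vanishing theorems in degree two in this
way from the $D_4$ type. We go on to degree six.

A unitary cuspidal representation $\pi$ of $\gl_{2n}(\A)$ is called
{\em symplectic of degree $2n$} if the partial $L$-function
$L^S(s,\pi,\wedge^2)$ has a pole at $s=1$. For $F\in\cA_2$, let $\chi_F$ be
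the associated character and $\Delta_F$ the norm of the relative
discriminant. In Section \ref{sec:nonvanishing} we obtain the theorem below.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $\pi_1,\dots,\pi_r$ be symplectic cuspidal representations over $k$
whose degrees add up to at most $6$, and assume $L(1/2,\pi_i)\neq0$ for all
$i$. Let $S$ be a sufficiently large finite set of places. Take any finite
set $\Sigma$ of places outside $S$ and any separable quadratic
$k_v$-algebras $F_v$ $(v\in\Sigma)$. Let $\cA$ be the set of $F\in\cA_2$
which split at all places of $S$, satisfy $F\otimes k_v\cong F_v$ for
$v\in\Sigma$, and satisfy
\[
L(1/2,\pi_i\otimes\chi_F)\neq0\qquad(i=1,\dots,r).
\]
\begin{enumerate}[{\rm (1)}]
\item There exists $F\in\cA$ with
$\Delta_F\leq c\prod_{v\in\Sigma}q_v^C$, where $c$ depends only on $k$,
$S$ and the $\pi_i$.
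\item For fixed $\Sigma$ and $F_v$, the number of $F\in\cA$ with
$\Delta_F\leq X$ is $\gg X^{1/C}(\log X)^{-2}$ as $X\to\infty$.
\end{enumerate}
\end{thm}

Neither the Ramanujan conjecture nor any local condition on the $\pi_i$ is
assumed. The theorem applies, for instance, to three cusp forms on
$\mathrm{PGL}_2$, holomorphic or not, and by \cite{neth} to the symmetric
fifth power of a holomorphic newform with trivial character and without
complex multiplication. Twisting first, we may start from any one quadratic
twist for which the central values are non-zero. We do need one such twist:
our method does not replace this hypothesis by a condition on root numbers.
We have not computed $C$.

In degree two, non-vanishing twists exist whenever the root number allows
it, by Waldspurger \cite{wald} and Friedberg--Hoffstein \cite{frho}. For
degree three, see Bump--Friedberg--Hoffstein \cite{bfhc}. In degree four,
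Radziwi\l\l\ and Yang \cite{raya} found non-vanishing twists by Dirichlet
characters of unrestricted order. For two holomorphic forms of level one,
Munshi \cite{muns} proved that one common non-vanishing quadratic twist
yields infinitely many. In higher degrees there are $p$-adic results for
cohomological forms under further hypotheses \cite{djr,krno}, and for
products of $L$-functions of elliptic curves over $\Q$ simultaneous
non-vanishing follows from Goldfeld's conjecture \cite{diac}. We know of no
published result on the quadratic twists of a general symplectic
$L$-function of degree six. Their first moment, the usual source of
statements like Theorem \ref{thm:main}, is out of reach.

We know no prehomogeneous vector space whose zeta function involves these
central values. In its place we use the integral of Bump and Ginzburg
\cite{bugi}, applied to a cusp form on the double cover of $\Sp_6$.
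The idea of moving this integral to the double cover is due to Bump,
Friedberg and Hoffstein, who applied it to Eisenstein series
(see \cite{bfhb,bfhc}). Like the zeta function of \cite{tani}, it is a sum
of Euler products indexed by $\cA_2$.

The main step is local. At almost every place we construct a vector which
detects only one local quadratic algebra on one side of the functional
equation, but detects all of them on the other side, with polynomial bounds
(Proposition \ref{prop:local}). That a local functional equation can force
several local algebras to occur was observed in \cite{suwa}, at a real place
in degree two. Now if a local condition had no solution of small conductor,
the zeta function of these vectors would be very small for large $\re(s)$.
It would then also be small at $\re(s)=-10$, where we isolate a term which
is not small.

The plan of the paper is as follows. Section \ref{sec:review} collects
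known facts on the metaplectic group. In Section \ref{sec:global} we define
the zeta function and decompose it. The local vectors are constructed in
Section \ref{sec:local}, and Section \ref{sec:nonvanishing} contains the
proof of Theorem \ref{thm:main}.

\bigskip
{\bf Notation.}
We write $\A$ for the adele ring of $k$ and fix a non-trivial character
$\psi$ of $\A/k$. For a group $R$ over $k$ we put
$[R]=R(k)\backslash R(\A)$. At a finite place $v$, the ring of integers, its
maximal ideal, a uniformizer and the order of the residue field are
$\go$, $\gp$, $\varpi$ and $q=q_v$. For a matrix $g$ over $k_v$, $\|g\|$ is
the largest absolute value of an entry, and for adelic matrices we take the
product over $v$. The matrix units are $E_{ij}$.

We identify $\cA_2$ with $k^\times/k^{\times2}$ and write $\chi_a$ for the
character attached to $a$. As a function of ideals it is zero at the
ramified primes. We write $a\sim_vb$ if $a/b\in k_v^{\times2}$. Let $D(a)$
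be the product of the $q_v$ for which $\ord_v(a)$ is odd. It agrees with
$\Delta_F$ up to a bounded factor.

\section{Review of the metaplectic group}\label{sec:review}

Here we fix notation for $G=\Sp_6$ and state the results on Whittaker
coefficients which we need. For $z\in\gl_3$ and a symmetric matrix $x$ of
size $3$, put
\[
m(z)=\begin{pmatrix}z&0\\0&{}^tz^{-1}\end{pmatrix},\qquad
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Let $N_M$ consist of the $m(z)$ with $z$ upper unitriangular, and $N_P$ of
the $n(x)$. Let $B$ be the Borel subgroup with unipotent radical
$N=N_MN_P$, and $K=\prod K_v$ the standard maximal compact subgroup.

The metaplectic double cover, and inverse images in it, are denoted by a
tilde. The cover splits uniquely over $G(k)$ and over unipotent subgroups.
At a place of odd residue characteristic $p$ it splits uniquely over $K_v$
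and over pro-$p$ subgroups. We regard all these as subgroups of $\ti G$.
The right translate of a function $\varphi$ by $g$ is written $g\varphi$.
For $a\in k$ put
\[
\psi_a(m(z)n(x))=\psi(z_{12}+z_{23}+ax_{33}),\qquad
W_a(\varphi)=\int_{[N]}\varphi(n)\psi_a(n)^{-1}dn.
\]
Then $W_a(m(c1_3)\varphi)=W_{ac^2}(\varphi)$ for $c\in k^\times$.

\begin{defn}
For an irreducible genuine cuspidal representation $\sigma$ of
$\ti G(\A)$, let $\cA_\sigma\subset\cA_2$ be the set of classes $a$ such
that $W_a\neq0$ on $\sigma$.
\end{defn}

We work with smooth vectors. Local Whittaker functionals are unique
\cite{szpr,lisu}, so $W_a$ is a product of non-zero local functionals
$W_{a,v}$ for $a\in\cA_\sigma$.

Let $v$ be a finite place such that $q$ is odd and $\psi_v$ has conductor
$\go$. Haar measures at $v$ give volume $1$ to the integral points. The Weil
index of the determinant defines a genuine unitary character $\gamma$ of the
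inverse image of $m(\gl_3(k_v))$, trivial on $m(\gl_3(\go))$. If $d$ lies
over $m(\diag(d_1,d_2,d_3))$, put $\lambda=\lambda(d)=(\ord d_i)_i\in\Z^3$.
Let $\delta$ be the modulus character of $B$. For $\alpha\in(\C^\times)^3$,
the genuine principal series with parameter $\alpha$ has the spherical vector
\[
\Phi_\alpha(nd\kappa)=\gamma(d)\delta(d)^{1/2}\alpha^\lambda
\qquad(n\in N(k_v),\ \kappa\in K_v).
\]

\begin{thm}[Ginzburg--Rallis--Soudry]\label{thm:descent}
Let $\pi_1,\dots,\pi_r$ be distinct symplectic cuspidal representations of
total degree $6$ with $L(1/2,\pi_i)\neq0$. There are an irreducible genuine
cuspidal representation $\sigma$ of $\ti G(\A)$ and $a_0\in\cA_\sigma$ with
the following properties.
\begin{enumerate}[{\rm (1)}]
\item For almost all $v$, $\sigma_v$ is spherical with a parameter $\alpha$
such that $\alpha_1^{\pm1},\alpha_2^{\pm1},\alpha_3^{\pm1}$ are the Satake
parameters of $\pi=\pi_1\boxplus\dots\boxplus\pi_r$ at $v$.
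\item If $a_0c\in\cA_\sigma$, then $L(1/2,\pi_i\otimes\chi_c)\neq0$ for all
$i$.
\end{enumerate}
\end{thm}

Here $\sigma$ is the descent of $\pi$; see \cite[Chapters 3 and 11]{grs} and
the summary in \cite[\S1]{lama}. The image of the descent consists of the
generic cuspidal representations whose theta lift to $\mathrm{SO}_5$
vanishes. Statement (2) is this fact for the additive character
$\psi(c\,\cdot)$, with respect to which $\sigma$ lifts to
$\pi\otimes\chi_c$. The theta lift does vanish, since otherwise some
$|\alpha_i|$ would be $q^{\pm1/2}$, whereas Luo, Rudnick and Sarnak
\cite{lrs} proved
\begin{equation}\label{eq:lrs}
|\alpha_i|^{\pm1}\leq q^{1/2-1/37}.
\end{equation}

We turn to the spherical Whittaker functions. For a Laurent polynomial
$P(\alpha)$, let $\ch[P]$ be the sum of the transforms of
$P\prod_{\beta>0}(1-\alpha^{-\beta})^{-1}$ under the Weyl group, where
$\beta$ runs over the positive roots of $\Sp_6$. Put
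$|\mu|=\sum|\mu_i|$. By Weyl's formula, $\ch[\alpha^\mu]$ is zero or, up to
sign, an irreducible character of $\Sp_6(\C)$ whose highest weight $\lambda$
has $|\lambda|\leq|\mu|$. This character occurs in the $|\lambda|$-th tensor
power of $\C^6$. So \eqref{eq:lrs} implies
\begin{equation}\label{eq:chbound}
|\ch[\alpha^\mu]|\leq(6q^{1/2-1/37})^{|\mu|}.
\end{equation}

\begin{prop}\label{prop:cs}
Let $a\in k_v$ have order $0$ or $1$. There is a number $e_a$, equal to
$\pm1$ in the first case and to $0$ in the second, for which the following
holds. Put
\[
P_a=\prod_i(1-e_aq^{-1/2}\alpha_i^{-1}),\qquad
P'_a=\frac{\prod_{i\leq j}(1-q^{-1}\alpha_i\alpha_j)}
{\prod_i(1-e_aq^{-1/2}\alpha_i)}.
\]
Let $\cW_{a,\alpha}(nd\kappa)$ be
$\psi_a(n)\gamma(d)\delta(d)^{1/2}\ch[\alpha^\lambda P_a]$ if
$\lambda_1\geq\lambda_2\geq\lambda_3\geq0$, and $0$ otherwise. Let
$w_0\in K_v$ represent the longest Weyl element. Then, in the domain of
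convergence,
\begin{equation}\label{eq:cs}
\int_{N(k_v)}\Phi_\alpha(w_0ng)\psi_a(n)^{-1}dn
=\prod_{i<j}(1-q^{-1}\alpha_i/\alpha_j)\cdot P'_a(\alpha)\,\cW_{a,\alpha}(g).
\end{equation}
Moreover $\cW_{a,\alpha}(1)=1$.
\end{prop}
\begin{proof}
For a unit $a$ this is the formula of \cite{bfha}. Both cases follow by the
method of Casselman and Shalika \cite{cash}, which applies because the
diagonal torus of $\ti G(k_v)$ is abelian and $\psi_a$ is trivial on
$N(\go)$. We record its two inputs.

The rank one integral for a short simple root is
$1-q^{-1}\alpha_i/\alpha_{i+1}$. For the long simple root, the set
$|x|=q^j$ $(j\geq1)$ contributes $(\alpha_3/q)^j$ times the integral of
$\psi(-ax)$ against a Weil index. This index is $1$ for even $j$, and a
constant multiple of the quadratic residue symbol for odd $j$. So the rank
one integral is $1+e_aq^{-1/2}\alpha_3$ if $\ord a=0$ and
$1-q^{-1}\alpha_3^2$ if $\ord a=1$. By uniqueness of Whittaker functionals,
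the left side of \eqref{eq:cs} divided by the factor in front of
$\cW_{a,\alpha}$ is therefore Weyl invariant.

For dominant $\lambda$, the expansion in Casselman's basis expresses the left
side at $g=d$ as $\gamma(d)\delta(d)^{1/2}$ times a linear combination of the
Weyl transforms of $\alpha^\lambda$. The coefficient of $\alpha^{-\lambda}$
is the Gindikin--Karpelevich factor
$\prod_{\beta>0}(1-q^{-1}\alpha^\beta)/(1-\alpha^\beta)$. These two facts
give \eqref{eq:cs}. Finally $\ch[P_a]=1$, because $(3,2,1)-\mu$ is singular
for every non-zero $\mu\in\{0,1\}^3$.
\end{proof}

A spherical $\sigma_v$ is a quotient of the principal series for some Weyl
transform of its parameter $\alpha$, and the Whittaker functionals of the
latter are multiples of the continued Jacquet integral. Hence the spherical
$\psi_a$-Whittaker function of $\sigma_v$, if there is one, is a multiple of
$\cW_{a,\alpha}$.

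\section{The global zeta function}\label{sec:global}

{\em From now on $\sigma$ and $a_0$ are as in Theorem \ref{thm:descent}.}

\subsection{A general construction}
Let $J=E_{13}-E_{22}+E_{31}$, so that $J^2=1$. Define one-parameter
subgroups $X_i=\{x_i(r)\}$ and $Y_i=\{y_i(r)\}$ by
\begin{alignat*}{2}
x_1(r)&=n(rE_{33}),&\qquad x_2(r)&=n(r(E_{23}+E_{32})),\\
x_3(r)&=n(r(E_{13}+E_{31})),&x_4(r)&=n(rJ),\\
x_5(r)&=n(r(E_{12}+E_{21})),&x_6(r)&=n(rE_{11}),\\
y_2(r)&=\bar n(rE_{33}),&y_3(r)&=\bar n(r(E_{23}+E_{32})).
\end{alignat*}
Put $Y=Y_2Y_3$, $N'=N_MX_2\cdots X_6$ and $U=N_MX_5X_6Y$. Let $H$ be the
image of the embedding
\[
\spl_2\longrightarrow G,\qquad
\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto
\begin{pmatrix}a1_3&bJ\\cJ&d1_3\end{pmatrix}.
\]
Its diagonal torus $T$ consists of the $t(x)=m(x1_3)$, and we put
$|t(x)|=|x|$. The group $TX_4$ is a Borel subgroup of $H$. Let $K_H$ be the
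standard maximal compact subgroup of $H(\A)$, and $w$ the image of
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
We have $w^{-1}Yw=X_5X_6$.

The group $U$ is generated by the root subgroups of positive weight for the
cocharacter $r\mapsto m(\diag(r,1,r^{-1}))$. This cocharacter commutes with
$H$, so $H$ normalizes $U$. Put $\psi_U(u)=\psi(u_{12}+u_{23})$. On the Lie
algebra of $U$, the form $u_{12}+u_{23}$ is half the trace pairing with
$\diag(e,-{}^te)$, where $e=E_{21}+E_{32}$. Since $eJ+J\,{}^te=0$, this
matrix commutes with $H$. So $H$ fixes $\psi_U$, and for $\varphi\in\sigma$
\[
\varphi_U(h)=\int_{[U]}\varphi(uh)\psi_U(u)^{-1}du
\]
is a genuine function on $H(k)\backslash\ti H(\A)$.

Let $e_1$ be the first basis vector of $k^6$. Rapid decay of cusp forms gives
$\varphi(g)\ll\|g^{-1}e_1\|^A$ for every $A>0$, and $UX_4$ fixes $e_1$.
Therefore
\begin{equation}\label{eq:decay}
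(g\varphi)_U(x_4(r)t\kappa)\ll_{\varphi,A}\|g\|^A|t|^{-A}
\qquad(g\in\ti G(\A),\ t\in\ti T(\A),\ \kappa\in\ti K_H).
\end{equation}

The group $\ti T(\A)$ is abelian, and the inverse image of the compact group
$\{t(x)\mid x\in\A^\times,\ x^2=1\}$ is central in $\ti G(\A)$. We fix a
unitary character $\omega$ of $\ti T(\A)/T(k)$ which extends the inverse of
the central character of $\sigma$. The character
$\omega^*(t)=\omega(wtw^{-1})$ is another such extension. Let $I(\omega,s)$
be the space of $\ti K_H$-finite functions on $\ti H(\A)$ with
$f(x_4(r)th)=\omega(t)|t|^{s+1}f(h)$. We identify these spaces for different
$s$ by restriction to $\ti K_H$.

Let $\cE(h,f,s)$ be the Eisenstein series of $f\in I(\omega,s)$. We use the
following facts from \cite[Chapter IV]{mowa}. It is meromorphic in $s$. It
equals the Eisenstein series of $M(s)f\in I(\omega^*,-s)$, where the
intertwining operator $M(s)$ is meromorphic. After multiplication by a
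non-zero polynomial in $s$, it is holomorphic for $|s|\leq20$ and uniformly
$O(|t|^{22})$ on a Siegel set, as its constant term is.

\begin{defn}
For $\varphi\in\sigma$ and $f\in I(\omega,s)$, the global zeta function is
\[
Z(\varphi,f,s)=\int_{[H]}\varphi_U(h)\cE(h,f,s)dh.
\]
\end{defn}

Here and below, a product of two genuine functions is viewed as a function
on the linear group.

\subsection{Decomposition of the zeta function}

\begin{prop}\label{prop:unfold}
With a suitable normalization of measures, for $\re(s)>9$ we have
\begin{align*}
Z(\varphi,f,s)&=\sum_{a\in\cA_\sigma}Z_a(\varphi,f,s),\\
Z_a(\varphi,f,s)&=\int_{K_H}\int_{T(\A)}\int_{Y(\A)}
W_a(ty\kappa\varphi)\,\omega(t)|t|^{s-5}f(\kappa)\,dy\,dt\,d\kappa.
\end{align*}
The integrals converge absolutely, and $\sum_aD(a)|Z_a(\varphi,f,s)|$ is
locally bounded in $s$.
\end{prop}
\begin{proof}
Unfolding the Eisenstein series gives
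\[
Z(\varphi,f,s)=\int_{K_H}\int_{[T]}
\mathcal C(t\kappa\varphi)\omega(t)|t|^{s-1}f(\kappa)\,dt\,d\kappa,
\]
where $\mathcal C(\varphi)$ is the integral of $\varphi\psi_U^{-1}$ over
$[UX_4]$, with $\psi_U$ extended trivially to $X_4$.

We use the exchange of roots \cite[Lemma 7.1]{grs}. Suppose that $X_i$ and
$Y_i$ normalize a unipotent group $R$ and fix a character of $[R]$, that
their commutators lie in $R$, and that the character pairs them
non-degenerately. Then the Fourier coefficient along $RY_i$ is the integral
over $Y_i(\A)$ of the translates of the coefficient along $RX_i$. We apply
this first with $i=3$ and $R=N_MX_4X_5X_6Y_2$, and then with $i=2$ and
$R=N_MX_3X_4X_5X_6$. In each case the character is $\psi_0$ on $N_M$ and
trivial on the other factors. The hypotheses are checked from
\begin{equation}\label{eq:commutator}
\bar n(c)n(x)\bar n(-c)=
\begin{pmatrix}1-xc&x\\-cxc&1+cx\end{pmatrix}.
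\end{equation}
The result is the coefficient along $(N',\psi_0)$. Its Fourier expansion
along $X_1$ is $\sum_{a\in k}W_a$, and $W_0=0$ by cuspidality. Since
$t(x)^{-1}\bar n(c)t(x)=\bar n(x^2c)$, we get
\[
\mathcal C(t\varphi)=|t|^{-4}\int_{Y(\A)}\sum_{a\in k^\times}W_a(ty\varphi)dy.
\]
Grouping the $a$ by square classes gives the formula, once absolute
convergence is known.

The function $\varphi$ is fixed by a compact open subgroup at the finite
places, and all its derivatives are bounded. Applying the simple root
subgroups, we find for every $A>0$ a bound
\[
|W_a(d\kappa\varphi)|\ll\phi(d_1/d_2)\phi(d_2/d_3)\phi(ad_3^2),
\]
uniform in $a\in k^\times$ and $\kappa\in\ti K$. Here $\phi$ is the
characteristic function of a compact set of finite adeles multiplied by
$\prod_{v|\infty}(1+|\cdot|_v)^{-A}$.

In the Iwasawa decomposition of $y=y_2(u)y_3(u')$ we have $d_1=1$, and at each
place $|d_2|^{-1}$ and $|d_2d_3|^{-1}$ are the norms of the vectors $(1,u')$
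and $(1,u,u',u',u'^2)$. As $(d_2d_3)^{-1}=(d_1/d_2)^2(d_2/d_3)$, the first two
factors of the bound are compactly supported in $y$ at the finite places, and
decay like an arbitrarily high power at the infinite places.

It remains to treat $\phi(ar^2)$, where $r=xd_3$ and $t=t(x)$. If it is
non-zero, then
$D(a)\ll|ar^2|_{\rm fin}^{-1}=|ar^2|_\infty|r|^{-2}$. Hence
$\sum_{a\in k^\times}D(a)\phi(ar^2)$ is $O(|r|^{-4})$ for $|r|\leq1$, and
decays like an arbitrarily high power as $|r|\to\infty$. Its integral against
$|x|^{\re(s)-5}$ converges for $\re(s)>9$ and is bounded by a power of
$|d_3|^{-1}$. This proves all the assertions.
\end{proof}

For factorizable data, $Z_a$ is the product of the local zeta functions
$Z_{a,v}$, defined by the same integral over $k_v$ with $W_{a,v}$ in place of
$W_a$. These converge by the same estimate. If $a\sim_vb$, then $Z_{a,v}$ and
$Z_{b,v}$ differ by a nowhere vanishing entire function of $s$, by
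uniqueness.

We need the local form of the exchange of roots. Let $\ell$ be a linear form
on $\sigma_v$ which transforms under $N'(k_v)$ by $\psi_0$. By
\eqref{eq:commutator},
\begin{equation}\label{eq:exchange}
\begin{split}
\ell(y_2(u)y_3(u')x_3(r)\varphi)&=\psi(-u'r)\,\ell(y_2(u)y_3(u')\varphi),\\
\ell(y_2(u)x_2(r)\varphi)&=\psi(-ur)\,\ell(y_2(u)\varphi).
\end{split}
\end{equation}
Put $\ell^Y(\varphi)=\int_{Y(k_v)}\ell(y\varphi)dy$. Integration over $Y_i$
preserves equivariance under the corresponding group $R$ of the proof above.
Integrating first over $Y_2$ and then over $Y_3$, we see that $\ell^Y$ is
invariant under $X_4(k_v)$. We apply this to
\[
\ell_{a,s}(\varphi)=\int_{T(k_v)}W_{a,v}(t\varphi)\omega(t)|t|^{s-5}dt.
\]
The function $h\mapsto\ell_{a,s}^Y(h\varphi)$ transforms like an element of
$I(\omega_v^{-1},-s)$, and $Z_{a,v}(\varphi,f,s)$ is its natural pairing with
$f$. In particular, at a finite place,
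\begin{equation}\label{eq:invariance}
Z_{a,v}(h\varphi,hf,s)=Z_{a,v}(\varphi,f,s)\qquad(h\in\ti H(k_v)).
\end{equation}

\begin{lem}\label{lem:badplace}
Let $v$ be any place. There are finitely many local data $\varphi_i,f_i$ and
meromorphic functions $c_i$ on $\C$ such that, for $a\in\cA_\sigma$, the sum
$\sum_ic_i(s)Z_{a,v}(\varphi_i,f_i,s)$ is a non-zero function exactly when
$a\sim_va_0$.
\end{lem}
\begin{proof}
Let $a$ run over representatives in $\cA_\sigma$ of the finitely many local
square classes which occur. It is enough to show that the $Z_{a,v}$ are
linearly independent and continue meromorphically, for then we can invert a
matrix of their values.

Fix $s$ with $\re(s)>9$. Suppose that $\sum c_aZ_{a,v}=0$ there, and put
$\ell=\sum c_a\ell_{a,s}$. Since the pairing is non-degenerate, $\ell^Y=0$.
By \eqref{eq:exchange} and two Fourier inversions, $\ell=0$. Evaluating at
$x_1(r)\varphi$ gives
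\[
\sum_ac_a\int_{k_v^\times}\psi(ax^2r)W_{a,v}(t(x)\varphi)
\omega(t(x))|x|^{s-5}d^\times x=0\qquad(r\in k_v).
\]
The summands are Fourier transforms of finite measures on the disjoint sets
$ak_v^{\times2}$, so each measure is zero. The integrands are even in $x$ by
the choice of $\omega$. Hence $c_aW_{a,v}=0$ and $c_a=0$.

For the continuation, note that $Z_{a,v}(\varphi,f,s)=\ell^Y_{a,s}(\varphi')$
with $\varphi'=\int f(\kappa)\kappa\varphi\,d\kappa$. Every smooth vector is a
finite sum of vectors $\int\phi(r)x_i(r)\varphi_1dr$ with
$\phi\in C_c^\infty(k_v)$; at infinite places this is the theorem of Dixmier
and Malliavin \cite{dima}. For such a vector, \eqref{eq:exchange} turns the
integral over $Y_i$ into convolution with the Schwartz function $\hat\phi$.
Doing this for $i=3$ and then $i=2$, we get
$Z_{a,v}(\varphi,f,s)=\ell_{a,s}(\varphi'')$ for a smooth vector $\varphi''$
independent of $s$. The function $W_{a,v}(t\varphi'')$ decays rapidly as
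$|t|\to\infty$. As $|t|\to0$ it has an asymptotic expansion in
$T$-finite functions, by admissibility of Jacquet modules at finite places and by
\cite[\S15.2]{wall} at infinite places. So its Mellin transform is
meromorphic.
\end{proof}

\section{The local zeta functions}\label{sec:local}

\subsection{Good places: Statements}
We fix a sufficiently large absolute constant $q_0$. A finite place $v$ is
called {\em good} if $q$ is odd and at least $q_0$, $\psi_v$ has conductor
$\go$, $\omega$ is trivial on $T(\go)$, and $\sigma_v$ is spherical with a
parameter satisfying \eqref{eq:lrs}. Almost all places are good.
{\em In this section $v$ is good and all implied constants are absolute.}

Let $\varphi^0\in\sigma_v$ be a spherical vector and
$f^0\in I(\omega_v,s)$ the spherical vector with $f^0(1)=1$.
For $a\in\cA_\sigma$ put
\[
R_a(\varphi,s)=Z_{a,v}(\varphi,f^0,s)/Z_{a,v}(\varphi^0,f^0,s).
\]
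This depends only on the class of $a$ in $k_v^\times/k_v^{\times2}$.
A star indicates the same object with $(\omega,s)$ replaced by
$(\omega^*,-s)$. Thus $R^*_a(\varphi,s)$ is defined in a left half plane, and
every statement below has a mirror image.

\begin{defn}
A vector $\sum_ic_ig_i\varphi^0$ with $g_i\in\ti G(k_v)$ is
{\em $A$-bounded} if $\|g_i\|\leq q^A$ for all $i$ and
$\sum|c_i|\leq q^A$. A family $\sum_ic_i(s)g_i\varphi^0$ with entire $c_i$ is
$A$-bounded if these bounds hold for $|s|\leq20$.
\end{defn}

\begin{prop}\label{prop:upper}
Let $10\leq\re(s)\leq12$ and $a\in\cA_\sigma$. The factors
$Z_{a,v}(\varphi^0,f^0,s)$ are non-zero, and so is their product over the
good places. If $\varphi$ is $A$-bounded, then
$|R_a(\varphi,s)|\leq q^{O(A+1)}$.
\end{prop}

The next proposition is the main local result.

\begin{prop}\label{prop:local}
For every $b\in k_v^\times$ there is an $O(1)$-bounded family $\varphi_b(s)$
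such that the following hold for all $a\in\cA_\sigma$.
\begin{enumerate}[{\rm (1)}]
\item Let $10\leq\re(s)\leq12$. If $a\not\sim_vb$ then
$R_a(\varphi_b(s),s)=0$. If $a\sim_vb$ then $|R_a(\varphi_b(s),s)|\geq1$.
\item The mean value of $\log|R^*_a(\varphi_b(s),s)|$ on the segment
$-10+i[0,1]$ is at least $-O(\log q)$.
\end{enumerate}
\end{prop}

A linear combination of the vectors in (1) for the two unit classes $b$
gives the following.

\begin{cor}\label{cor:sign}
For each $s_0\in10+i[0,1]$ there is an $O(1)$-bounded vector $\varphi$ with
$R_a(\varphi,s_0)=\chi_a(\gp)$ for all $a\in\cA_\sigma$. The same holds for
$R_a^*$ and $s_0\in-10+i[0,1]$.
\end{cor}

\subsection{Good places: Proofs}
We replace $a$ and $b$ by fixed representatives of order $0$ or $1$ of their
local square classes. By Proposition \ref{prop:cs} we may then assume
$W_{a,v}(g\varphi^0)=\cW_{a,\alpha}(g)$. Let $\tau\in\ti T(k_v)$ lie over
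$t(\varpi)$.

Let $K(j)\subset K_v$ be the principal congruence subgroup of level $\gp^j$,
with $K(0)=K_v$. An $A$-bounded vector is fixed by $K(j)$ for $j\geq2A+1$.
If $\varphi$ is fixed by $K(j)$, then \eqref{eq:exchange} shows that for
every $\ell$ as there,
\begin{equation}\label{eq:support}
\ell(y\varphi)=0\qquad(y\in Y(k_v),\ \|y\|>q^{3j}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By \eqref{eq:chbound}, $|\cW_{a,\alpha}(d)|\leq8\delta(d)^{1/2}q^{|\lambda|/2}$.
Also $\delta(\tau)^{1/2}=q^{-6}$. So \eqref{eq:support} with $j=0$ gives
\[
Z_{a,v}(\varphi^0,f^0,s)
=\sum_{l\geq0}\omega(\tau)^lq^{-l(s-5)}\cW_{a,\alpha}(\tau^l)=1+O(q^{-9}).
\]
For a given $a\in\cA_\sigma$ our normalization changes only finitely many
factors of the Euler product, so the first assertion follows.

Let $\|g\|\leq q^A$. In the integral for $Z_{a,v}(g\varphi^0,f^0,s)$ we may
assume $\|y\kappa g\|\leq q^{O(A+1)}$ by \eqref{eq:support}. Then
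$\cW_{a,\alpha}(\tau^ly\kappa g)$ vanishes unless $l\geq-O(A+1)$, and is at
most $q^{O(A+1)-4l}$ in absolute value. Summing over $l$ gives the bound.
\end{proof}

We choose even positive integers $m_1<\dots<m_6$, with $m_1$ large and each
of the others large in terms of its predecessors. The conditions imposed
below involve only exponents of $\gp$, so the $m_i$ are absolute constants.
Let $\Lambda$ be the lattice of symmetric matrices with
\[
n(\Lambda)=x_1(\gp^{-m_1})\cdots x_6(\gp^{-m_6}).
\]
Let $s_\lambda$ be the Schur function of $\gl_3$. Define
$\Psi_\alpha(nd\kappa)$ to be
$\psi_0(n)\gamma(d)\delta(d)^{1/2}s_\lambda(\alpha)$ if
$\lambda_1\geq\lambda_2\geq\lambda_3$, and $0$ otherwise.

\begin{lem}\label{lem:stable}
We have
$\int_\Lambda\Psi_\alpha(wn(x))\psi(-bx_{33})dx=P'_b(\alpha)$.
\end{lem}
\begin{proof}
Both sides are Laurent polynomials, so we may take $\alpha$ in the domain of
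convergence. Let $w_M$ represent the longest Weyl element of $m(\gl_3)$. The
Casselman--Shalika formula for $\gl_3$ says
\begin{equation}\label{eq:gl3}
\int_{N_M(k_v)}\Phi_\alpha(w_Mug)\psi_0(u)^{-1}du
=\prod_{i<j}(1-q^{-1}\alpha_i/\alpha_j)\cdot\Psi_\alpha(g).
\end{equation}
The element $w$ normalizes $N_M$ and fixes $\psi_0$ on it, and $w_Mw$
represents the longest Weyl element. By \eqref{eq:cs}, the integral over all
symmetric matrices is thus $P'_b(\alpha)$. We show that it equals the
integral over $\Lambda$, using Rodier's device \cite{rodi}.

Let $d_0$ be a diagonal similitude whose adjoint action multiplies the three
simple root subgroups by $\varpi^{-2}$, $\varpi^{-2}$ and
$\varpi^{-2}b^{-1}$. Put $K'=d_0K(1)d_0^{-1}$ and $N_1=K'\cap N(k_v)$. Then
$\psi'(g)=\psi(g_{12}+g_{23}+bg_{36})$ is a character of $K'$ which equals
$\psi_b$ on $N_1$. The intersection of $K'$ with the opposite Borel subgroup
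lies in $K_v$ and in the kernel of $\psi'$. By the Iwahori factorization, the
average $\Phi'$ of $\psi_b(n)^{-1}n\Phi_\alpha$ over $N_1$ transforms under
$K'$ by $\psi'$.

Suppose $\Phi'(g)\neq0$, and write $gd_0=p\kappa$ with $\kappa\in K_v$ and $p$
in the Borel subgroup of $\mathrm{GSp}_6$. The inducing character is trivial
on every conjugate of $B\cap K(1)$ by that Borel subgroup. So the linear form
$u_{12}+u_{23}+u_{36}$ vanishes on
$\kappa^{-1}\operatorname{Lie}(B)\kappa$ modulo $\gp$. This form is the trace
pairing with a regular nilpotent element of the opposite Borel subalgebra,
and such an element lies in no other Borel subalgebra. Hence
$\kappa\in B(\go)w_0K(1)$, and $\Phi'$ is supported on $\ti Bw_0N_1$.

Let $\Psi'$ be the same average of $\Psi_\alpha$. By \eqref{eq:gl3},
$\Psi'(wn(x))=0$ unless $n(x)\in N_1$. The group $N_M$ acts unitriangularly
in the coordinates $x_1,\dots,x_6$, and the entries of $N_1$ lie in
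$\gp^{-O(1)}$. By the choice of the $m_i$, the group $n(\Lambda)$ therefore
contains $N_1\cap N_P$ and is normalized by $N_1\cap N_M$. A change of
variables now shows that neither of the two integrals changes when
$\Psi_\alpha$ is replaced by $\Psi'$. For $\Psi'$ they are equal.
\end{proof}

For $\epsilon\in\{\pm1\}^3$ write
$\alpha_\epsilon=(\alpha_1^{\epsilon_1},\alpha_2^{\epsilon_2},\alpha_3^{\epsilon_3})$,
so that $\alpha^\epsilon$ is the product of its entries. For $l\in\Z$ put
\[
\eta(l)=\ch[(\alpha_1\alpha_2\alpha_3)^lP_aP'_b],\qquad
\Pi(\zeta)=\prod_\epsilon(1-\alpha^\epsilon\zeta).
\]

\begin{lem}\label{lem:bessel}
\begin{enumerate}[{\rm (1)}]
\item There is $l_0=O(1)$ such that for $t\in\ti T(k_v)$ with $|t|=q^{-l}$,
\[
\int_\Lambda\cW_{a,\alpha}(twn(x))\psi(-bx_{33})dx=
\begin{cases}\gamma(t)|t|^6\eta(l)&l\geq l_0,\\0&l\leq-l_0.\end{cases}
\]
\item The sequence $\eta$ satisfies the linear recurrence whose coefficients
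are those of $\Pi$.
\item Both $\eta(0)$ and $\eta(-4)$ are $1+O(q^{-1/37})$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) and (2) we may take $\alpha$ generic, by continuity. Put
$\Delta(\alpha)=\prod_{i\leq j}(1-\alpha_i^{-1}\alpha_j^{-1})$. For a
symmetric Laurent polynomial $P$, summing first over permutations gives
\begin{equation}\label{eq:cosets}
\ch[\alpha^\lambda P]=\sum_\epsilon
s_\lambda(\alpha_\epsilon)P(\alpha_\epsilon)/\Delta(\alpha_\epsilon).
\end{equation}
So $\eta(l)$ is a linear combination of the $(\alpha^\epsilon)^l$, which
proves (2).

For $x\in\Lambda$ write $wn(x)=nd\kappa$; then $\|n\|,\|d\|\leq q^{O(1)}$.
If $l\leq-l_0$, the last entry of $\lambda(td)$ is negative and the
integrand vanishes. If $l\geq l_0$, that entry is non-negative and
$\psi_a(tnt^{-1})=\psi_0(n)$. Then \eqref{eq:cosets} gives
\[
\cW_{a,\alpha}(twn(x))=\gamma(t)|t|^6\sum_\epsilon(\alpha^\epsilon)^l
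\frac{P_a(\alpha_\epsilon)}{\Delta(\alpha_\epsilon)}
\Psi_{\alpha_\epsilon}(wn(x)).
\]
Now (1) follows from Lemma \ref{lem:stable} and \eqref{eq:cosets}.

The product $P_aP'_b$ is one of finitely many fixed polynomials in the six
quantities $q^{-1/2}\alpha_i^{\pm1}$, and its constant term is $1$. So
\eqref{eq:chbound} gives the estimate for $\eta(0)$. The Weyl element
$(\mu_1,\mu_2,\mu_3)\mapsto(-\mu_3,-\mu_2,-\mu_1)$ has sign $1$, whence
\[
\ch[\alpha^{\mu-(4,4,4)}]=\ch[\alpha^{(-\mu_3,-\mu_2,-\mu_1)}].
\]
The estimate for $\eta(-4)$ follows in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Put
\[
\varphi_1=\int_{\gp^{-m_1}}\psi(-br)x_1(r)\varphi^0dr,\qquad
\varphi_i=\int_{\gp^{-m_i}}x_i(r)\varphi_{i-1}dr\quad(i=2,3).
\]
By the choice of the $m_i$, the group $y_i(\gp^{m_i})$ fixes $\varphi_{i-1}$
for $i=2,3$, and $\bar n(\gp^{m_4}J)$ fixes $\varphi_3$. Then
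\eqref{eq:exchange} gives $\ell^Y(\varphi_3)=\ell(\varphi_1)$ for every
$\ell$.

Let $\Gamma(h)=\ell_{a,s}^Y(h\varphi_3)$. The value
$W_{a,v}(t(x)\varphi_1)$ is $q^{m_1}\cW_{a,\alpha}(t(x))$ if
$ax^2\equiv b\bmod\gp^{m_1}$, and $0$ otherwise. Hence $\Gamma(1)=0$ if
$a\neq b$. If $a=b$, only units $x$ contribute, and $\Gamma(1)$ is
independent of $s$ and at least $1$. The same is true of $\Gamma^*(1)$.

Put $j=m_4/2$, $\vartheta=\omega^*(\tau)q^{s+1}$ and
$\nu=\omega^*(\tau)\omega(\tau)^{-1}q^{2s}$. We define
\[
\varphi_b(s)=(\vartheta^j\tau^j-\vartheta^{j+1}\tau^{j+1})\varphi_3,
\]
which is an $O(1)$-bounded family. Let $f$ and $f'$ be the images of $f^0$ and
$f^{0*}$ under the operator $\vartheta^j\tau^{-j}-\vartheta^{j+1}\tau^{-j-1}$.
By \eqref{eq:invariance}, $Z_{a,v}(\varphi_b(s),f^0,s)$ is the pairing of
$\Gamma$ with $f$, and $Z^*_{a,v}(\varphi_b(s),f^{0*},s)$ is the pairing of
$\Gamma^*$ with $f'$. We have
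\[
wx_4(r)\tau^{-j}=w\tau^{-j}x_4(\varpi^{2j}r),\qquad
f^0(w\tau)=\vartheta,\qquad f^{0*}(w\tau)=\vartheta/\nu.
\]
Therefore
\begin{equation}\label{eq:sections}
f(wx_4(r))=0,\qquad f'(wx_4(r))=\nu^j(1-\nu)\qquad(r\in\gp^{-m_4}).
\end{equation}
The flag variety of $H(k_v)$ is the disjoint union of the images of
$wx_4(\gp^{-m_4})$ and $\bar n(\gp^{m_4+1}J)$. On each piece the pairing is
given by the measure $c_v\,dr$, where $c_v=(1+q^{-1})^{-1}$. On the second
piece $\Gamma$ and $\Gamma^*$ are constant.

We prove (1). Replacing a section by its translate under $\tau$ multiplies
its integral over $\bar n(k_vJ)$ by $\omega(\tau)q^{1-s}=\vartheta/\nu$. So
\eqref{eq:sections} gives
\begin{align*}
Z_{a,v}(\varphi_b(s),f^0,s)&=c_v\Gamma(1)\int_{k_v}f(\bar n(rJ))dr\\
&=c_v\Gamma(1)\nu^j(1-\nu)\int_{k_v}f^0(\bar n(rJ))dr.
\end{align*}
The last integral is $1+O(q^{-10})$, and $|\nu|\geq q^{20}$. This proves (1).

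We prove (2). Put $\zeta=\omega^*(\tau)\gamma(\tau)q^{s-1}$, so that
$\nu=\beta q^2\zeta^2$ with $|\beta|=1$. By \eqref{eq:sections},
\begin{equation}\label{eq:dual}
\begin{split}
c_v^{-1}Z^*_{a,v}(\varphi_b(s),f^{0*},s)
={}&\nu^j(1-\nu)\int_{\gp^{-m_4}}\Gamma^*(wx_4(r))dr\\
&+\Gamma^*(1)\int_{\gp^{m_4+1}}f'(\bar n(rJ))dr.
\end{split}
\end{equation}
The second term is a Laurent polynomial in $\zeta$ with exponents $O(1)$. In
the first term we move $Y$ across $w$, which turns it into $X_5X_6$. By
\eqref{eq:support} we may restrict the integration to
$x_5(\gp^{-m_5})x_6(\gp^{-m_6})$. Inserting the definition of $\varphi_3$, we
find that the first integral in \eqref{eq:dual} is
\[
\int_{T(k_v)}\omega^*(t)|t|^{-s-5}
\int_\Lambda\cW_{a,\alpha}(twn(x))\psi(-bx_{33})\,dx\,dt.
\]
By Lemma \ref{lem:bessel} (1), \eqref{eq:dual} is thus a Laurent series in
$\zeta$ with exponents at least $-O(1)$, and for some $l_1=O(1)$ its
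coefficient of $\zeta^{l+2j}$ is $(\beta q^2)^j\eta'(l)$ for all $l\geq l_1$,
where
\[
\eta'(l)=\eta(l)-\beta q^2\eta(l-2).
\]
By Lemma \ref{lem:bessel} (2), the product $P(\zeta)$ of \eqref{eq:dual} and
$\Pi(\zeta)$ is a Laurent polynomial with exponents $O(1)$.

Let $\mu$ be the largest absolute value of a coefficient of $P$. The
polynomial $\Pi$ has degree $8$, its first and last coefficients are $1$, and
the others are at most $q^{O(1)}$. Dividing $P$ by $\Pi$, we get
$|\eta'(l)|\leq q^{O(1)}\mu$ for $l_1\leq l<l_1+8$. Running the recurrence
backwards gives the same bound for $\eta'(0)$ and $\eta'(-2)$. On the other
hand, by Lemma \ref{lem:bessel} (3),
\[
|\eta'(0)+\beta q^2\eta'(-2)|=|\eta(0)-\beta^2q^4\eta(-4)|\geq1.
\]
Hence $\mu\geq q^{-O(1)}$.

The line $\re(s)=-10$ corresponds to the circle $|\zeta|=q^{-11}$. The Mahler
measure of a polynomial of degree $n$ is at least $2^{-n}$ times its largest
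coefficient. So the mean of $\log|P|$ on this circle is at least
$-O(\log q)$. Both $\Pi$ and $Z^*_{a,v}(\varphi^0,f^{0*},s)$ are close to $1$
there. Thus $\log|R_a^*(\varphi_b(s),s)|$ has mean at least $-O(\log q)$ over
a period. The period $2\pi/\log q$ is less than $1$, and the function is at
most $O(\log q)$ by Proposition \ref{prop:upper}. This gives (2).
\end{proof}

\section{Non-vanishing of quadratic twists}\label{sec:nonvanishing}

Let $S$ be a finite set containing all places which are not good. Implied
constants may now depend on $k$, $\sigma$, $S$ and on choices made from them,
but not on $\Sigma$. Exponents written $O(1)$ remain absolute. For a finite
set $\Sigma$ disjoint from $S$, put $Q=\prod_{v\in\Sigma}q_v$, and let $\gu$
run over the square-free ideals prime to $S\cup\Sigma$.

The next lemma isolates one term of a sum over $\cA_2$.

\begin{lem}\label{lem:isolate}
Fix $a_1\in\cA_2$ and $A>0$. Let $B_a$ $(a\in\cA_2)$ be complex numbers with
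$\sum_aD(a)|B_a|\leq E$ and
$|\sum_aB_a\chi_a(\gu)|\leq\varepsilon\Nm(\gu)^A$ for all $\gu$. Then
\[
B_{a_1}\ll_{a_1,A}Q^2(EV^{-1/4}+\varepsilon V^A)\qquad(V\geq1).
\]
\end{lem}
\begin{proof}
The series $\sum_\gu\chi_a(\gu)\chi_{a_1}(\gu)\Nm(\gu)^{-z}$ is
$L(z,\chi_{aa_1})/\zeta_k(2z)$ without the Euler factors at $S\cup\Sigma$ and
at the primes where $\chi_a$ or $\chi_{a_1}$ ramifies. Mellin inversion, a
shift to $\re(z)=3/4$ and the convexity bound give
\[
\sum_\gu\chi_a(\gu)\chi_{a_1}(\gu)e^{-\Nm(\gu)/V}=\rho_aV+O(QD(a)V^{3/4}).
\]
Here $\rho_a=0$ for $a\neq a_1$, and $\rho_{a_1}\gg Q^{-1}$. Multiply by $B_a$
and sum over $a$. The left side becomes $O(\varepsilon V^{A+1})$, and the
lemma follows.
\end{proof}

Take the tensor product over $v\in S$ of the combinations in Lemma
\ref{lem:badplace}, and write it as $\sum_ic_i(s)\varphi_i\otimes f_i$. For
$\varphi\in\bigotimes_{v\notin S}\sigma_v$ put
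\[
Z(\varphi,s)=\sum_ic_i(s)Z(\varphi_i\otimes\varphi,f_i\otimes f^0,s),
\]
where $f^0$ and $\varphi^0$ now also denote the products of the spherical
vectors outside $S$. Each $M(s)(f_i\otimes f^0)$ is a finite combination, with
meromorphic coefficients, of sections which are spherical outside $S$. We
multiply all the $c_i$ by one non-zero polynomial which removes the poles in
$|s|\leq20$ coming from the $c_i$, from these coefficients and from the
Eisenstein series. Then $Z(\varphi,s)$ is holomorphic in this disc, and by
\eqref{eq:decay},
\begin{equation}\label{eq:trivial}
Z(g\varphi^0,s)\ll\|g\|^{30}\qquad(|s|\leq20)
\end{equation}
for all $g$ with trivial components at $S$.

We apply Proposition \ref{prop:unfold} to both sides of the functional
equation of the Eisenstein series. For $\varphi=\otimes\varphi_v$ and
$|s|\leq20$ we obtain
\begin{alignat}{2}
Z(\varphi,s)&=\sum_{a\in\cA_\sigma}\Xi_a(s)\prod_{v\notin S}R_a(\varphi_v,s)
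&\qquad&(10\leq\re(s)\leq12),\label{eq:right}\\
Z(\varphi,s)&=\sum_{a\in\cA_\sigma}\Xi^*_a(s)\prod_{v\notin S}R^*_a(\varphi_v,s)
&&(-12\leq\re(s)\leq-10).\label{eq:left}
\end{alignat}
Here $\Xi_a$ and $\Xi_a^*$ are the terms for $\varphi=\varphi^0$. They are
holomorphic, and $\sum D(a)|\Xi_a(s)|$ and $\sum D(a)|\Xi^*_a(s)|$ are bounded
in the respective regions. By Lemma \ref{lem:badplace} and Proposition
\ref{prop:upper}, $\Xi_{a_0}$ is not identically zero, while $\Xi_a=0$ unless
$a\sim_va_0$ for all $v\in S$.

\begin{lem}\label{lem:dualterm}
There is $a_1\in\cA_\sigma$ such that $\Xi^*_{a_1}$ is not identically zero.
\end{lem}
\begin{proof}
Otherwise $Z(\varphi,s)=0$ for all $\varphi$ and $s$, by \eqref{eq:left}. Take
$s_0\in10+i[0,1]$ with $\Xi_{a_0}(s_0)\neq0$. By \eqref{eq:right} and
Corollary \ref{cor:sign}, $\sum_a\Xi_a(s_0)\chi_a(\gu)=0$ for all square-free
$\gu$ prime to $S$. Lemma \ref{lem:isolate} with $\varepsilon=0$ and
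$V\to\infty$ gives $\Xi_{a_0}(s_0)=0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:whittaker}
There is an absolute constant $C$ such that, for every $\Sigma$ and all
$b_v\in k_v^\times$ $(v\in\Sigma)$, some $a\in\cA_\sigma$ satisfies
\[
a\sim_va_0\ \ (v\in S),\qquad a\sim_vb_v\ \ (v\in\Sigma),\qquad D(a)\ll Q^C.
\]
\end{thm}
\begin{proof}
Let $X\geq1$, and suppose that every $a\in\cA_\sigma$ with these local
conditions has $D(a)\geq X$. We have to show $X\ll Q^C$.

Fix $a_1$ as in Lemma \ref{lem:dualterm}; it does not depend on $\Sigma$. Put
\[
B_a(s)=\Xi^*_a(s)\prod_{v\in\Sigma}R^*_a(\varphi_{b_v}(s),s)
\qquad(a\in\cA_\sigma).
\]
By Proposition \ref{prop:local} (2), the mean of $\log|B_{a_1}|$ on
$-10+i[0,1]$ is at least $-O(1)\log Q$ plus the mean of
$\log|\Xi^*_{a_1}|$, which is a finite constant. With Proposition
\ref{prop:upper}, we find a point $s_0$ of this segment such that
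\begin{equation}\label{eq:Bbounds}
|B_{a_1}(s_0)|\gg Q^{-O(1)},\qquad\sum_aD(a)|B_a(s_0)|\ll Q^{O(1)}.
\end{equation}

For each $\gu$ define a factorizable family $\varphi_\gu(s)$. Its component is
$\varphi_{b_v}(s)$ for $v\in\Sigma$, the vector of Corollary \ref{cor:sign} for
$R^*$ and $s_0$ for $v\mid\gu$, and $\varphi^0$ elsewhere. Then
$z_\gu(s)=Z(\varphi_\gu(s),s)$ is holomorphic for $|s|\leq20$, and by
\eqref{eq:left},
\[
z_\gu(s_0)=\sum_aB_a(s_0)\chi_a(\gu).
\]
All components of $\varphi_\gu(s)$ are $O(1)$-bounded. So \eqref{eq:trivial}
gives
\[
z_\gu(s)\ll(Q\Nm(\gu))^{O(1)}\qquad(|s|\leq20).
\]
By Proposition \ref{prop:local} (1), the only non-zero terms of
\eqref{eq:right} for $\varphi_\gu(s)$ are those where $a$ satisfies the local
conditions. These have $D(a)\geq X$. Hence Proposition \ref{prop:upper} gives
\[
z_\gu(s)\ll(Q\Nm(\gu))^{O(1)}X^{-1}\qquad(|s-11|\leq1).
\]
We apply the two-constants theorem in the region between these two circles.
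On the segment $-10+i[0,1]$, the harmonic measure of the small circle is at
least an absolute constant $\varrho>0$. Therefore
\[
\sum_aB_a(s_0)\chi_a(\gu)\ll(Q\Nm(\gu))^{O(1)}X^{-\varrho}.
\]

Let $A$ be an absolute constant larger than the exponents here and in
\eqref{eq:Bbounds}. Lemma \ref{lem:isolate} gives
\[
Q^{-A}\ll Q^{A+2}(V^{-1/4}+V^AX^{-\varrho})\qquad(V\geq1).
\]
Take $V$ to be a large constant multiple of $Q^{8A+8}$, so that the first term
on the right is absorbed by the left side. What remains is
$X^\varrho\ll Q^{2A+2}V^A$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may discard repetitions among the $\pi_i$. Infinitely many cuspidal
representations of $\mathrm{PGL}_2(\A)$ have non-zero central value
\cite{frho}. Adding some of them if necessary, we may assume that the total
degree is $6$. Let $\sigma$ and $a_0$ be as in Theorem \ref{thm:descent}, and
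let $S$ contain the places which are not good.

Let $d_v\in k_v^\times$ correspond to $F_v$, and apply Theorem
\ref{thm:whittaker} with $b_v=a_0d_v$. The algebra $F$ corresponding to
$a/a_0$ has the prescribed completions, and $\Delta_F\ll D(a)\ll Q^C$. By
Theorem \ref{thm:descent} (2) it belongs to $\cA$. This proves (1).

Now fix $\Sigma$ and the $F_v$. Applying (1) to $\Sigma\cup\{v\}$, we obtain
for every $v\notin S\cup\Sigma$ an element of $\cA$ which ramifies at $v$ and
has $\Delta_F\ll q_v^C$. By the prime ideal theorem, this discriminant is at
most $X$ for $\gg X^{1/C}/\log X$ places $v$. An algebra with $\Delta_F\leq X$
ramifies at no more than $\log X/\log2$ finite places. This proves (2).
\end{proof}

\end{document}
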